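\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\Leb}{\lambda}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{Homogeneous approximation for billiards in arbitrary polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

By a \emph{flat surface} we mean a closed, connected, oriented surface $M$ with a metric $d$ that is Euclidean away from a finite set $\Sigma$ of cone points. The cone angles are arbitrary. Write $X$ for the unit tangent bundle of $M\setminus\Sigma$, $\pi:X\to M$ for the projection and $F^t$ for the geodesic flow. On $X$, ``almost every'' refers to Liouville measure. Parallel transport around loops in $M\setminus\Sigma$ gives a group of rotations, the \emph{holonomy}, which is trivial exactly for translation surfaces.

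Call a function $f:\R^+\to\R^+$ \emph{admissible} if it is non-increasing and $\int_1^\infty f(t)\,dt=\infty$. Extending a definition of Chaika \cite{Ch}, we say that $M$ has the \emph{Khinchin property} if, for each admissible $f$, almost every $v\in X$ satisfies $d(\pi F^tv,\pi v)<f(t)$ for an unbounded set of $t>0$.

\begin{thm}\label{main}
Every flat surface has the Khinchin property. Moreover, for each admissible $f$ and almost every $v$ there are times $t_n\to\infty$ such that
$$F^{t_n}v\to v\qquad\text{and}\qquad d(\pi F^{t_n}v,\pi v)=o(f(t_n)).$$
\end{thm}

\begin{cor}\label{polygon}
Let $P$ be any polygon, rational or not, possibly with holes, and let $f$ be admissible. For almost every initial position and direction, the billiard trajectory $x(t)$ in $P$ satisfies
$$\liminf_{t\to\infty}\frac{|x(t)-x(0)|}{f(t)}=0.$$
\end{cor}

On the way we prove the following.

\begin{thm}\label{ergodic}
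The geodesic flow on a flat surface with infinite holonomy is ergodic. In particular, the billiard flow is ergodic in every polygon having an angle that is an irrational multiple of $\pi$.
\end{thm}

Our starting point is the case of trivial holonomy.

\begin{thm}\label{chaika}
(Chaika \cite{Ch}; Khinchin in genus one) Translation surfaces have the Khinchin property.
\end{thm}

\begin{rem}
Theorem \ref{chaika} covers the rational polygons. Its proof, like the refinements in \cite{MTW}, approximates directions by those of periodic cylinders of definite area, which are plentiful by a theorem of Vorobets \cite{Vo2}. In an irrational polygon no such supply of cylinders is known, and even the existence of one periodic orbit is the subject of recent work \cite{Fo2}. Recurrence theorems for general systems, such as Boshernitzan's \cite{Bo}, cannot go below the rate $1/t$, as a badly approximable linear flow on the torus shows. Theorem \ref{main} allows, for instance, $f(t)=1/(t\log t\log\log t)$ for large $t$, with no condition on the angles.

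In place of cylinders we use the self-intersections of a single orbit. Each of them is the base of a geodesic loop, and the directions of these loops take the role of the rationals. We have no separation estimate for these directions, so the usual second moment argument is unavailable. Lemma \ref{lines} and Proposition \ref{ubiq} are designed to do without one.
\end{rem}

\begin{rem}
Ergodicity was proved for a dense $G_\delta$ set of polygons in \cite{KMS}, for explicit Liouville polygons in \cite{Vo1}, and recently for all irrational triangles in \cite{OA}. We need it for all surfaces of infinite holonomy and do not know a reference, so we give a complete proof. The strategy of that proof is not ours; see the acknowledgments.
\end{rem}

\begin{rem}
The divergence of $\int f$ cannot be dropped from Theorem \ref{main}, by Khinchin's convergence theorem on the torus. On every flat surface it is also necessary for returns that make an angle $\alpha$ with the initial direction satisfying $|\sin\alpha|\geq\eta>0$. Indeed, an orbit of length $T$ crosses a fixed Euclidean disc $O(T)$ times. So the points of a chord that lie within $w$ of a crossing at such an angle have length $O(wT/\eta)$, and the Borel--Cantelli lemma applies along dyadic $T$. For surfaces of infinite holonomy we do not prove the convergence statement for nearly parallel or antiparallel returns.
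\end{rem}

Scale $M$ to have area $1$. Let $\Leb$ be Lebesgue measure on the circle of directions, normalized to have mass $1$, and let $B(\theta,r)$ be the open arc of radius $r$ radians about $\theta$. In a Euclidean chart we write $v=(x,\theta)$, and Liouville measure is $\mu=\text{area}\times\Leb$.

Until the proof of Theorem \ref{main} we assume that the holonomy is infinite. Then $M$ is not a flat torus, so $\Sigma\neq\emptyset$. By Gauss--Bonnet the sum $\Theta$ of the cone angles is a positive multiple of $2\pi$.

A vector $v\in X$ identifies the tangent plane at $\pi v$ with $\R^2$, by the oriented isometry sending $v$ to $(1,0)$. Let $K\subset\R^2$ be compact and convex with $0\in K$. We say $v$ is \emph{$K$-clear} if no geodesic segment from $\pi v$ with displacement in $K$ meets $\Sigma$. In that case the exponential map is a local isometry from a neighborhood of $K$ to $M\setminus\Sigma$, so it takes every segment in $K$ to a geodesic.

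\begin{lem}\label{clear}
The set of $v$ that are not $K$-clear has measure at most $\frac{\Theta}{2\pi}\operatorname{area}(K)$.
\end{lem}
\begin{proof}
Such a $v$ is joined to a cone point by a segment with displacement in $K$. The segment and $v$ are determined by three parameters: the direction $\varphi$ of the segment at the cone point, its length $\ell$, and the angle $\alpha$ that it makes with $v$. The parameter $\varphi$ ranges over circles of total length $\Theta$, and $\mu$ pulls back to $\frac1{2\pi}\ell\,d\ell\,d\varphi\,d\alpha$. Integrate over the parameters with $(\ell\cos\alpha,\ell\sin\alpha)\in K$.
\end{proof}

We begin with Theorem \ref{ergodic}. Let $G$ be the generator of $F^t$ and let $H$ be the generator of the perpendicular flow $\Psi^s$. In a chart with complex coordinate $z$ we have
$$G=P+Q,\qquad H=i(P-Q),\qquad\text{where } P=e^{i\theta}\partial_z,\quad Q=e^{-i\theta}\partial_{\bar z}.$$
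The operators $P$ and $Q$ are globally defined and commute, and $-Q$ is the formal adjoint of $P$. For $b\in L^2(X)$ write $b=\sum_{n\in\mathbb Z}b_n$ for the Fourier decomposition along the fibers, so that $b_n$ has the form $g(x)e^{in\theta}$ in each chart. Then $P$ raises the index by one and $Q$ lowers it by one. All norms below are those of $L^2(\mu)$.

\begin{lem}\label{energy}
Suppose that $b\in L^2(X)$ vanishes over a neighborhood of $\Sigma$ and that $Gb,Hb\in L^2(X)$. Then for every $j$,
$$\|Pb_j\|^2=\|Qb_j\|^2\leq\|Gb\|\,\|Hb\|.$$
\end{lem}
\begin{proof}
Each $b_n$ has compact support and first derivatives in $L^2$. Approximating it by smooth functions and integrating by parts gives $\|Pb_n\|=\|Qb_n\|$. Call the square of this number $e_n$. Since
$$(Gb)_n=Pb_{n-1}+Qb_{n+1}\qquad\text{and}\qquad -i(Hb)_n=Pb_{n-1}-Qb_{n+1},$$
we have
$$e_{n-1}-e_{n+1}=\operatorname{Re}\langle (Gb)_n,-i(Hb)_n\rangle\leq\|(Gb)_n\|\,\|(Hb)_n\|.$$
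Now $e_n\to0$, because $\sum e_n=\|Pb\|^2<\infty$. Sum over $n=j+1,j+3,\dots$ and apply Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ergodic}]
Let $u$ be an invariant function with $|u|\leq1$. We approximate $u$ by functions $b$ for which $\|Gb\|\,\|Hb\|$ is small. Fix $0<\delta<1/2$ and $L\geq1$, and put
$$K_\rho=\{(a_1,a_2):a_1^2/L^2+L^2a_2^2\leq\rho^2\},\qquad r(v)=\sup\{\rho\leq 1: v\text{ is }K_\rho\text{-clear}\}.$$
Suppose that $v$ is $K_{\rho+\rho'}$-clear and is moved by parallel transport along a vector of $K_{\rho'}$. The result is $K_\rho$-clear, because $K_{\rho'}+K_\rho=K_{\rho+\rho'}$. Hence in each chart $r$ is locally Lipschitz in $x$, with
$$|Gr|\leq 1/L,\qquad |Hr|\leq L.$$
The ellipse $K_\rho$ has area $\pi\rho^2$, so Lemma \ref{clear} gives $\mu(r<\rho)\leq\Theta\rho^2/2$ for $\rho\leq1$.

Let $\chi=\phi(r)$, where $\phi=0$ on $[0,\delta^2]$, $\phi=1$ on $[\delta,1]$, and $\phi(r)=\log(r/\delta^2)/\log(1/\delta)$ in between. Each dyadic range of $r$ contributes at most $2\Theta$ to $\int r^{-2}d\mu$. Therefore
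$$\int\phi'(r)^2\,d\mu\leq\kappa^2,\qquad\text{where }\kappa^2=\frac{6\Theta}{\log(1/\delta)},$$
and so $\|G\chi\|\leq\kappa/L$ and $\|H\chi\|\leq\kappa L$.

Put $\epsilon=\delta^2/(2L)$. Since $K_{\delta^2}$ contains the disc of radius $2\epsilon$, the function $\chi$ vanishes over the $2\epsilon$-neighborhood of $\Sigma$. Let
$$u_\epsilon=\frac1{2\epsilon}\int_{-\epsilon}^{\epsilon}u\circ\Psi^s\,ds,\qquad b=\chi u_\epsilon.$$
Over points at distance more than $\epsilon$ from $\Sigma$, the maps $\Psi^s$ with $|s|\leq\epsilon$ are smooth and preserve $G$. There we have $Gu_\epsilon=0$ and $Hu_\epsilon=(u\circ\Psi^\epsilon-u\circ\Psi^{-\epsilon})/(2\epsilon)$. It follows that
$$\|Gb\|\,\|Hb\|\leq\frac{\kappa}{L}\Big(\kappa L+\frac{L}{\delta^2}\|u\circ\Psi^\epsilon-u\circ\Psi^{-\epsilon}\|\Big)$$
and
$$\|b-u\|\leq\delta\sqrt{\Theta/2}+\|u_\epsilon-u\|.$$
The flow $\Psi^s$ preserves $\mu$ and is strongly continuous on $L^2$. So, letting first $L\to\infty$ and then $\delta\to0$, we obtain functions $b$ converging to $u$ in $L^2$ with $\|Gb\|\,\|Hb\|\to0$.

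By Lemma \ref{energy}, $Pu_j=Qu_j=0$ as distributions, for every $j$. Thus $u_j$ is a constant multiple of $e^{ij\theta}$ in each connected chart, that is, $u_j$ is invariant under parallel transport. If $u_j\neq0$, then $e^{ij\alpha}=1$ for every rotation angle $\alpha$ in the holonomy. The holonomy is infinite, so this forces $j=0$. Hence $u$ is constant.

The double of a polygon is a flat surface whose geodesic flow has the billiard flow as a factor. A corner of angle $\alpha$ becomes a cone point of angle $2\alpha$, and rotation by $2\alpha$ belongs to the holonomy. This gives the statement about billiards.
\end{proof}

We turn to close returns. Set $c=1/(16\Theta)$. Let $\Delta$ be an open disc of radius $\delta$ such that the closure of the concentric disc $3\Delta$ is an embedded Euclidean disc missing $\Sigma$. We use $3\Delta$ as a chart. Let $I$ be a finite union of open arcs and let $n\geq1$. Define $E_T$ to be the set of $v\in2\Delta\times I$ such that
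\begin{enumerate}
\item $v$ is $[-T,T]\times[-4c/T,4c/T]$-clear, and
\item for some $t\in[n+1,T-1]$ we have $F^tv\in3\Delta\times I$ and $|\pi F^tv-\pi v|\leq c/T$.
\end{enumerate}

Most of the work lies in the next statement, which serves as our Dirichlet theorem.

\begin{prop}\label{key}
With $C_1=c/8000$, for all $\Delta$, $I$ and $n$ as above,
$$\liminf_{T\to\infty}\mu(E_T)\geq C_1\delta^2\Leb(I)^3.$$
\end{prop}

Its proof rests on a fact about lines in the plane. A crossing of two lines produces a length of at least $w$ on which they are $w$-close. The lemma says that, up to a constant, these lengths add up, however the crossings cluster.

\begin{lem}\label{lines}
Let $\ell_1,\dots,\ell_N$ be lines in the plane, not necessarily distinct, and let $w>0$. Suppose that $Y$ of the pairs $i<j$ cross transversally at a point of a set $\Delta$. Call a point of $\ell_i$ \emph{close} if it is within distance $w$ of some $\ell_j$ with $j>i$. Then the close points within distance $Nw/15$ of $\Delta$ have total length at least $wY/1000$, the lengths being summed over $i$.
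\end{lem}
\begin{proof}
Write $D(z,s)$ for the closed disc of radius $s$ about $z$, and $m(z,s)$ for the number of $i$ such that $\ell_i$ meets it. For each crossing point $z\in\Delta$, let $s(z)$ be the largest number $s$ of the form $2^jw/15$, $j\geq0$, such that
$$m(z,s)\geq30s/w.$$
This inequality holds for $j=0$ because two lines pass through $z$, and it implies $s\leq Nw/30$. By the Vitali covering lemma there are crossing points $z_k\in\Delta$, with $s_k=s(z_k)$, such that the discs $D(z_k,2s_k)$ are disjoint and the discs $D(z_k,6s_k)$ cover all crossing points in $\Delta$. By the maximality of $s_k$,
\begin{equation}\label{count}
Y\leq\sum_k\tfrac12\,m(z_k,8s_k)^2\leq28800\sum_k s_k^2/w^2.
\end{equation}

Fix $k$ and write $z=z_k$, $s=s_k$ and $m=m(z,s)\geq2$. Each of the $m$ lines meeting $D(z,s)$ has a chord of length at least $3s$ in $D(z,2s)$. These chords have total length at least $3ms\geq90s^2/w$. We claim that their close points have length at least $30s^2/w$.

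If $s\leq w/4$, the disc $D(z,2s)$ has diameter at most $w$. Every chord except the one of largest index then consists of close points, which gives length at least $3(m-1)s\geq45s^2/w$.

Suppose $s>w/4$. At each point of a chord that is not close, center a segment of length $w$ perpendicular to the chord. These segments are pairwise disjoint. This is clear for two on the same chord. If two on different chords met, their centers would be within $w$ of each other, and the center on the chord of smaller index would be close. The segments lie in $D(z,4s)$, so the points that are not close have length at most $16\pi s^2/w<51s^2/w$. This proves the claim.

The discs $D(z_k,2s_k)$ are disjoint and lie within $Nw/15$ of $\Delta$. By the claim and \eqref{count}, they contain close points of total length at least $30\sum s_k^2/w\geq wY/960$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
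For $v\in X$, call a complete crossing of $3\Delta$ by the orbit of $v$ a \emph{pass} if it meets $\Delta$ and has direction in $I$. Let $\ell_1,\dots,\ell_N$ be the lines carrying the passes made during $[0,T-1]$, in order of time. Let $Y$ be the number of pairs of them that cross transversally in $\Delta$.

Parametrize oriented lines by their direction $\theta$ and their signed distance $p$ from the center of $\Delta$. By Theorem \ref{ergodic} and Birkhoff's theorem, for almost every $v$ the counting measure of the $\ell_i$, divided by $T$, converges weakly to $dp\,d\Leb(\theta)$ on $(-\delta,\delta)\times I$. Crossing transversally in $\Delta$ is an open condition on a pair of lines. For fixed directions $\theta,\theta'$, the measure $dp\,dp'$ is $|\sin(\theta-\theta')|$ times the area element of the crossing point. Hence
$$\liminf_{T\to\infty}\frac{Y}{T^2}\geq\frac{\pi\delta^2}{2}\iint_{I\times I}|\sin(\theta-\theta')|\,d\Leb\,d\Leb\geq\frac{\pi}{8}\delta^2\Leb(I)^3.$$
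For the second inequality, note that $\Leb\{\theta':|\sin(\theta-\theta')|<a\}\leq a$, and take $a=\Leb(I)/2$.

By Lemma \ref{clear}, the vectors that are not $[-2T,2T]\times[-4c/T,4c/T]$-clear have measure at most $1/\pi$. So for all large $T$ there is a set of $v$ of measure at least $1/2$ which are clear for this rectangle and satisfy
$$N\leq3\delta T,\qquad Y\geq\tfrac14\delta^2\Leb(I)^3T^2.$$
Fix such a $v$. Every $F^sv$ with $0\leq s\leq T$ satisfies (1). Apply Lemma \ref{lines} with $w=c/T$. Since $Nw/15<\delta$, the close points that it provides lie in $2\Delta$. When $w<\delta$, each of them is within $w$ of a point of a later pass. The orbit needs time at least $\delta$ to leave $3\Delta$ before that pass begins.

Let $E_T'$ be defined like $E_T$, but with $t\in[\delta,T-1]$ in (2). We have shown that the orbit of $v$ spends time at least
$$wY/1000\geq c\,\delta^2\Leb(I)^3T/4000$$
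in $E_T'$ during $[0,T]$. Integrating over $v$ and using the invariance of $\mu$ gives $\mu(E_T')\geq C_1\delta^2\Leb(I)^3$.

It remains to discard the short returns. The set $E_T'\setminus E_T$ is contained in
$$\{v:d(\pi F^tv,\pi v)\leq c/T\text{ for some }t\in[\delta,n+1]\}.$$
These sets decrease as $T$ grows. If $v$ lies in all of them and its orbit never meets $\Sigma$, then $v$ is tangent to a geodesic loop based at $\pi v$. There are only countably many such loops at each point, because the exponential map is a local isometry where it is defined. So $\mu(E_T'\setminus E_T)\to0$.
\end{proof}

A clear close return can be tilted into a loop. Let $\hat d$ be the path metric on $X$ given in charts by $|dx|^2+d\theta^2$.

\begin{lem}\label{tilt}
Suppose that $I$ has diameter less than $\eta/2$ and that $T$ is large in terms of $\delta$ and $\eta$. If $(x,\theta)\in E_T$, then there are $\theta_0$ and $\ell\in(n,T]$ such that the arc $J=B\big(\theta_0,\frac{2c}{T\ell}\big)$ contains $\theta$, and every $v'=(x,\theta')$ with $\theta'\in J$ satisfies
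$$d(\pi F^\ell v',x)\leq\ell\,|\theta'-\theta_0|\qquad\text{and}\qquad\hat d(F^\ell v',v')<\eta.$$
\end{lem}
\begin{proof}
Let $K$ be the rectangle in (1) and let $t$ be as in (2). For large $T$ the disc of radius $3c/T$ about $(t,0)$ lies in $K$, and the exponential map sends it isometrically into $3\Delta$. Some point $z$ with $|z-(t,0)|\leq c/T$ is sent to $x$. Let $\ell=|z|\in(n,T]$ and let $\theta_0$ be the direction at $x$ of the segment from $0$ to $z$. The angle between $\theta_0$ and $\theta$ is acute and its sine is at most $c/(T\ell)$. So $\theta\in J$.

For $\theta'\in J$, the vector $z'$ of length $\ell$ in direction $\theta'$ satisfies $|z'-z|\leq\ell|\theta'-\theta_0|<2c/T$. Hence $z'$ lies in the same disc. Its image is $\pi F^\ell v'$, which gives the first inequality. In the chart $3\Delta$, the angle from $v'$ to $F^\ell v'$ equals the angle from $(x,\theta)$ to $F^t(x,\theta)$, since each is the rotational part of the isometry from this disc into $3\Delta$. That angle is less than $\eta/2$ in absolute value. So the second inequality holds once $2c/T<\eta/2$.
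\end{proof}

Next comes a Borel--Cantelli statement of ubiquity type. It assumes nothing about the number of the approximating directions, their separation, or the distribution of their lengths.

\begin{prop}\label{ubiq}
Let $f$ be positive and non-increasing, and let $T_k$ increase to infinity with
\begin{equation}\label{lac}
\sum_{k\geq m}f(T_k)\leq4f(T_m)\qquad\text{for all }m.
\end{equation}
Let $U$ be an open subset of the circle, and let $\mathcal R$ be a set of pairs $(\theta,\ell)$, with $\ell>0$, such that $B(\theta,f(\ell)/\ell)\subset U$. For $C>0$ put
$$D_k=\bigcup_{(\theta,\ell)\in\mathcal R,\ \ell\leq T_k}B\Big(\theta,\frac{C}{T_k\ell}\Big).$$
Then $\sum_kT_kf(T_k)\,\Leb(D_k\setminus U)\leq4C\Leb(U)$.
\end{prop}
\begin{proof}
We may assume that $U$ is not the whole circle. Let $J$ be a component of $U$, of length $|J|$ in radians, and consider the pairs $(\theta,\ell)\in\mathcal R$ with $\theta\in J$, if there are any. Each satisfies $f(\ell)/\ell\leq|J|/2$. Let $\ell_J>0$ be the infimum of their $\ell$, and let $m$ be the least index for which one of them has $\ell\leq T_m$. For those with $\ell\leq T_m$ we have $f(T_m)\leq f(\ell)$. Therefore
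$$f(T_m)/\ell_J\leq|J|/2.$$

These pairs contribute nothing to $D_k$ for $k<m$. For $k\geq m$, their arcs extend beyond $J$ by at most $C/(T_k\ell_J)$ on each side. So, measured in radians, their contribution to the sum is at most
$$\sum_{k\geq m}T_kf(T_k)\frac{2C}{T_k\ell_J}\leq\frac{8Cf(T_m)}{\ell_J}\leq4C|J|.$$
Add this over the components of $U$.
\end{proof}

\begin{lem}\label{times}
If $f$ is admissible and tends to $0$, there is a sequence $T_k$ increasing to infinity that satisfies \eqref{lac} and has $\sum_kT_kf(T_k)=\infty$.
\end{lem}
\begin{proof}
By monotonicity $\sum_{j\geq0}2^jf(2^j)=\infty$. Sort the indices $j$ into groups according to the integer $i$ for which $2^{-i-1}<f(2^j)\leq2^{-i}$. Each group is finite, and its sum is at most four times the term of its largest index. Take for the $T_k$ the numbers $2^j$, where $j$ is the largest index of a nonempty group. Their sum $\sum T_kf(T_k)$ diverges, and \eqref{lac} holds because each $i$ occurs at most once.
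\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function $\min(f(t),1/t)$ is admissible. Indeed, either it equals $f$ for large $t$, or there are arbitrarily large $s$ with $f(s)>1/s$, and then its integral over $[s/2,s]$ is at least $1/2$. So we may assume that $f$ tends to $0$. Fix $\eta>0$ and let
$$A_n=\{v:\ d(\pi F^tv,\pi v)<f(t)\text{ and }\hat d(F^tv,v)<\eta\text{ for some }t>n\}.$$
These sets are open and decreasing. It suffices to show that $A=\bigcap_nA_n$ has full measure. Applying this to $f/j$ and $\eta=1/j$, for every $j\geq 1$, then gives the sequence $t_n$.

If the holonomy is finite, the cover of $M\setminus\Sigma$ that trivializes it completes to a translation surface. The projection to $M$ does not increase distances, and directions on the cover are constant along orbits. So $\mu(A)=1$ by Theorem \ref{chaika}.

Suppose that the holonomy is infinite. Take $\Delta$, $I$ and $n$ as in Proposition \ref{key}, with $I$ of diameter less than $\eta/2$. Take $T_k$ from Lemma \ref{times}, omitting finitely many terms so that Lemma \ref{tilt} applies to all of them. For a subset $S$ of $X$, write $S(x)$ for its fiber over $x$.

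Fix $x\in2\Delta$. Let $U=A_n(x)$, and let $\mathcal R$ consist of all pairs $(\theta_0,\ell)$ with $B(\theta_0,f(\ell)/\ell)\subset U$. Define $D_k$ as in Proposition \ref{ubiq}, with $C=2c$. We claim that
$$E_{T_k}(x)\setminus U\subset D_k\setminus U.$$
Given $\theta$ in the left side, take $\theta_0$, $\ell$ and $J$ from Lemma \ref{tilt}. If $f(\ell)\geq2c/T_k$, that lemma would give $J\subset U$, which is false because $\theta\in J$. So $f(\ell)<2c/T_k$. The arc $B(\theta_0,f(\ell)/\ell)$ therefore lies in $J$, and by the same lemma it lies in $U$. Thus $(\theta_0,\ell)\in\mathcal R$ and $\theta\in D_k$, as claimed.

Apply Proposition \ref{ubiq} and integrate over $x\in2\Delta$ to get
$$\sum_kT_kf(T_k)\,\mu(E_{T_k}\setminus A_n)\leq8c.$$
Since $\sum T_kf(T_k)=\infty$, we have $\mu(E_{T_k}\setminus A_n)\to0$ along a subsequence. By Proposition \ref{key}, $\mu(A_n\cap(2\Delta\times I))\geq C_1\delta^2\Leb(I)^3$. The right side does not depend on $n$, so
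$$\mu(A\cap(2\Delta\times I))\geq C_1\delta^2\Leb(I)^3.$$

Now work in a fixed chart and let $\delta\to0$. By the Lebesgue differentiation theorem, for almost every $x$ the inequality
$$\Leb(A(x)\cap I)\geq\frac{C_1}{4\pi}\Leb(I)^3$$
holds for all of the countably many $I$ that are finite unions of arcs with rational endpoints and have diameter less than $\eta/2$. By approximation it holds for every measurable $I$ contained in an arc of length $\eta/4$. Taking for $I$ the part of such an arc outside $A(x)$ shows that this part is null. Hence $\Leb(A(x))=1$ for almost every $x$, and $\mu(A)=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{polygon}]
Apply Theorem \ref{main} to the double of $P$. The projection to $P$ does not increase distances, sends geodesics to billiard trajectories, and sends Liouville measure to Liouville measure.
\end{proof}

\section{Acknowledgments}
The question, and the idea of answering it through a Dirichlet theorem and a ubiquity argument, come from \cite{Ch}; for ubiquity in general see \cite{BDV}. Lemma \ref{clear} is a standard integral-geometric count, of the kind found in \cite{GR}. The stopping time in Lemma \ref{lines} is of Calder\'on--Zygmund type.

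The identity behind Lemma \ref{energy} is the flat case of one due to Guillemin and Kazhdan \cite{GK}, and its use on translation surfaces goes back to Forni \cite{Fo1}. The plan of proving ergodicity by showing that the angular Fourier coefficients of an invariant function are parallel is, to our knowledge, that of \cite{FM} and \cite{OA}. We claim no originality for it, and the argument of \cite{OA} may well extend beyond triangles.

\begin{thebibliography}{MTW}
\bibitem[BDV]{BDV} V. Beresnevich, D. Dickinson and S. Velani, \emph{Measure theoretic laws for lim sup sets}, Mem. Amer. Math. Soc. 179 (2006), no. 846.
\bibitem[Bo]{Bo} M. Boshernitzan, \emph{Quantitative recurrence results}, Invent. Math. 113 (1993), 617--631.
\bibitem[Ch]{Ch} J. Chaika, \emph{Homogeneous approximation for flows on translation surfaces}, arXiv:1110.6167.
\bibitem[Fo1]{Fo1} G. Forni, \emph{Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus}, Ann. of Math. 146 (1997), 295--344.
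\bibitem[Fo2]{Fo2} G. Forni, \emph{Existence of a periodic orbit for billiards in polygons}, arXiv:2606.10102.
\bibitem[FM]{FM} G. Forni and N. Moll, \emph{Cohomological equation for geodesic flows on flat surfaces}, preprint.
\bibitem[GK]{GK} V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980), 301--312.
\bibitem[GR]{GR} E. Gutkin and M. Rams, \emph{Growth rates for geometric complexities and counting functions in polygonal billiards}, Ergodic Theory Dynam. Systems 29 (2009), 1163--1183.
\bibitem[KMS]{KMS} S. Kerckhoff, H. Masur and J. Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986), 293--311.
\bibitem[MTW]{MTW} L. Marchese, R. Trevi\~no and S. Weil, \emph{Diophantine approximations for translation surfaces and planar resonant sets}, arXiv:1502.05007.
\bibitem[OA]{OA} OpenAI, \emph{Ergodicity of triangular billiards with an irrational angle}, preprint, September 2026, github.com/openai/math.
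\bibitem[Vo1]{Vo1} Ya. Vorobets, \emph{Ergodicity of billiards in polygons}, Sb. Math. 188 (1997), 389--434.
\bibitem[Vo2]{Vo2} Ya. Vorobets, \emph{Periodic geodesics on generic translation surfaces}, Contemp. Math. 385 (2005), 205--258.
\end{thebibliography}

\end{document}
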